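\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{known}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[The logarithmic integral]{The Paley-Wiener-Ingham Theorem for Schr\"odinger Evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact limit on the decay of a Schr\"odinger evolution which vanishes on a half-space at one time. Unless the solution is zero, its tail has a convergent logarithmic integral at every other time. The potential may be large, complex, time dependent and singular, in scale invariant Lebesgue classes. For polynomial non-linearities we deduce Ingham's theorem: a non-zero solution with compactly supported data can decay like $e^{-\theta(|x|)}$ if and only if $\int^\infty\theta(r)r^{-2}dr<\infty$. The uniqueness statements follow from an inequality between the tails at two times which requires no support hypothesis.
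\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with the spatial decay, at two different times, of solutions of
\begin{equation}\label{eq}
\partial_tu=i(\Delta u+V(x,t)u),\qquad (x,t)\in\R^n\times[0,T],
\end{equation}
and of differences of solutions of the semi-linear equation
\begin{equation}\label{nls}
\partial_tu=i(\Delta u+F(u)).
\end{equation}
Our aim is to decide exactly how small $u(\cdot,T)$ can be at infinity when $u(\cdot,0)$ is supported in a compact set or in a half-space.

For the free equation the answer is classical. With $\widehat f(\xi)=(2\pi)^{-n/2}\int e^{-ix\cdot\xi}f\,dx$,
\begin{equation}\label{free}
|e^{iT\Delta}u_0(x)|=(2T)^{-n/2}\,|\widehat f(x/2T)|,\qquad f=e^{i|x|^2/4T}u_0 .
\end{equation}
Paley and Wiener \cite[Theorem XII]{PW} proved:
\vskip.05in
A non-zero function $0\le\phi\in L^2(\R)$ is the modulus of the Fourier transform of a function vanishing on a half-line if and only if $\int|\log\phi(\xi)|(1+\xi^2)^{-1}d\xi<\infty$.
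\vskip.05in
The companion result for compact supports is due to Ingham \cite{In}:
\vskip.05in
Let $\theta\geq0$, with $\theta(r)/r$ non-increasing. There is a non-zero $f$, supported in a prescribed interval, with $\widehat f(\xi)=O(e^{-\theta(|\xi|)})$ if and only if
\begin{equation}\label{ingham}
\int_1^\infty\frac{\theta(r)}{r^2}\,dr<\infty .
\end{equation}
\vskip.05in
See \cite{BRS} for higher dimensional versions and their use for Schr\"odinger equations without potential.

Formula \eqref{free} and the analyticity behind these theorems are lost in the presence of a rough potential. Uniqueness for solutions vanishing on a half-line at two times was obtained by Zhang \cite{Zh} for the cubic equation, using inverse scattering. General non-linearities were treated by Kenig, Ponce and Vega \cite{KPV03}. Ionescu and Kenig \cite{IK} allowed unbounded potentials, such as $V\in L^{(n+2)/2}$, for solutions vanishing on a half-space at both times. Escauriaza, Kenig, Ponce and Vega extended to \eqref{eq} the uncertainty principles of Hardy \cite{EKPV10} and of Morgan \cite{EKPV11}. In \cite[Section 4]{EKPV12} they recalled Ingham's theorem and asked for a corresponding characterization of the decay of solutions of \eqref{nls} with compactly supported data. To our knowledge, the best result on this question is the following.

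\begin{known}[\cite{KPV14}]
Let $u\in C([0,T]:L^2(\R^n))$ solve \eqref{eq}, where $V$ is bounded and $\|V\|_{L^1([0,T]:L^\infty(|x|>r))}\to0$ as $r\to\infty$. If $u(\cdot,0)$ is supported in $\{x_1\le a\}$ and $e^{\epsilon|x_1|}u(\cdot,T)\in L^2$ for some $\epsilon>0$, then $u\equiv0$.
\end{known}

A magnetic version, again with exponential decay, was given in \cite{SWZZ}. These proofs start from the persistence of the weights $e^{\lambda x_1}$, so they say nothing about any subexponential rate. We shall show that the true threshold is \eqref{ingham}.

Fix $p,q\in(1,\infty)$ with $2/p+n/q=2$, and define $p_0,q_0\in(2,\infty)$ by $2/p_0=1-1/p$ and $2/q_0=1-1/q$. Then $2/p_0+n/q_0=n/2$. Our hypotheses are
\begin{equation}\label{hypV}
V\in Z=L^1_tL^\infty_x+L^p_tL^q_x,\qquad \lim_{r\to+\infty}\|V\one_{\{x_1>r\}}\|_Z=0,
\end{equation}
and
\begin{equation}\label{hypu}
u\in C([0,T]:L^2(\R^n))\cap L^{p_0}_tL^{q_0}_x .
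\end{equation}
We measure the decay of $u$ by
$$
m(r,t)=\Big(\int_{x_1>r}|u(x,t)|^2dx\Big)^{1/2}.
$$

\begin{theorem}\label{T1}
Let $u\not\equiv0$ solve \eqref{eq}, with \eqref{hypV} and \eqref{hypu}. If $u(\cdot,0)$ is supported in $\{x_1\le a\}$ for some $a\in\R$, then
\begin{equation}\label{logint}
\int_1^\infty\frac{\log m(r,T)}{r^2}\,dr>-\infty .
\end{equation}
\end{theorem}

\underline{Remarks:} (a) Thus a solution with such data vanishes if $e^{\theta(x_1)}u(\cdot,T)\in L^2(x_1>1)$ for a non-decreasing $\theta\ge0$ which violates \eqref{ingham}. Examples are $\theta(r)=r/\log r$ and $\theta(r)=r/(\log r\log\log r)$ for large $r$. No regularity of $\theta$ is required.

(b) The result is optimal. If $\theta\geq0$ is non-decreasing and satisfies \eqref{ingham}, then \eqref{free} and the Paley-Wiener theorem give a non-zero free solution with such data and $m(r,T)\le e^{-\theta(r)}$ for $r\geq 1$.

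(c) The limit in \eqref{hypV} is automatic for the $L^p_tL^q_x$ part of $V$. For $V\in L^1_tL^\infty_x$, the second condition in \eqref{hypu} follows from the first by Strichartz estimates. So Theorem \ref{T1} contains the theorem of \cite{KPV14}. The two times may be exchanged by considering $\overline u(x,T-t)$.
\vskip.05in

Theorem \ref{T1} is the extreme case of a general relation between the two tails.

\begin{theorem}\label{T2}
There is $c_*=c_*(n,p)>0$ with the following property. Let $u$ solve \eqref{eq}, with \eqref{hypV} and \eqref{hypu}. Let $P>0$ and $Q\geq1$ be functions on $[1,\infty)$, with $Q$ non-decreasing and unbounded, such that
\begin{equation}\label{PQ}
m(P(s),0)\le e^{-s},\qquad m(Q(s),T)\le e^{-s}\qquad\text{for all large }s.
\end{equation}
If
\begin{equation}\label{crit}
\sup_{S\geq1}\Big(c_*T\int_1^S\frac{ds}{Q(s)}-P(S)\Big)=+\infty,
\end{equation}
then $u\equiv0$.
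\end{theorem}

\underline{Remarks:} (a) Taking multiples of $s^{1/\nu}$ and $s^{1-1/\nu}$ for $P$ and $Q$, with $1<\nu<\infty$, one gets the principles of Hardy and Morgan with decay in a half-space only. The constants so obtained are not the optimal ones.

(b) In the theorem of \cite{KPV14} the support hypothesis can be replaced by the condition $\exp(e^{Ax_1})u(\cdot,0)\in L^2$ with $c_*\epsilon AT>1$. For the Fourier transform, results of this kind go back to Hirschman \cite{Hi}.

(c) Apart from the value of $c_*$, condition \eqref{crit} is sharp whenever $Q(s)/s^\gamma$ is non-decreasing for some $\gamma>1/2$. This is shown at the end of section 4.
\vskip.05in

We turn to \eqref{nls}. Below, $F'$ is the real differential of $F:\C\to\C$.

\begin{theorem}\label{T3}
Let $F\in C^1$, with $F(0)=0$ and $F'(0)=0$, and let
$$
u_1,u_2\in C([0,T]:L^2(\R^n))\cap L^{2(n+2)/n}(\R^n\times[0,T])
$$
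solve \eqref{nls}. Assume that $u_1,u_2$ are bounded, or else that for some $\beta>0$ one has $|F'(z)|\le C(1+|z|^\beta)$ and $u_1,u_2\in L^{\beta(n+2)/2}(\R^n\times[0,T])$. Then Theorems \ref{T1} and \ref{T2} apply to $u=u_1-u_2$. In particular, if $u_1(\cdot,0)=u_2(\cdot,0)$ on $\{x_1>a\}$ and \eqref{logint} fails for $u$, then $u_1\equiv u_2$.
\end{theorem}

For $F(u)=\pm|u|^\alpha u$ this covers the usual $L^2$ solutions up to the mass critical power, and the usual $H^1$ solutions up to the energy critical power, both powers included. Our last result answers the question of \cite{EKPV12} for polynomial non-linearities, such as the cubic one.

\begin{theorem}\label{T4}
Let $F$ be a polynomial in $u,\overline u$ without constant or linear terms, and let $T>0$. Let $\theta:[0,\infty)\to[0,\infty)$ be non-decreasing, with $\theta(r)/r$ non-increasing. Then \eqref{nls} has a bounded solution $0\not\equiv u\in C([0,T]:L^2(\R^n))$ with
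$$
u(\cdot,0)\ \text{compactly supported},\qquad e^{\theta(|x|)}u(\cdot,T)\in L^2(\R^n),
$$
if and only if \eqref{ingham} holds. In that case one can take $u(\cdot,0)\in C_0^\infty(\R^n)$.
\end{theorem}

The idea of the proof is as follows. Suppose that $u$ has size $e^{-s}$ on a half-space $\{x_1>a_0\}$ at time $t_0$, and on $\{x_1>a_1\}$ at time $T$. We show that it has size $e^{-\kappa s}$ on a set which extends \emph{beyond} the convex hull of these half-spaces, by a distance of order $\sqrt{s(t-t_0)}$ for $t$ near $t_0$. If $a_1=Q(s)$, the boundary of the convex hull moves to the right by about $Q(s)(t-t_0)/T$. The best choice of $t$ gives a net displacement to the left of order $Ts/Q(s)$. We repeat this at the levels $s=S,\kappa S,\kappa^2S,\dots$, and the displacements add up to the integral in \eqref{crit}. The iteration is in the spirit of Bang's real variable proof of the Denjoy-Carleman theorem \cite{Ba}, \cite{NSV}.

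The single step rests on a Carleman estimate for the repulsive oscillator $\Delta+|x|^2$. Its weight is bounded, so no a priori decay of $u$ is needed. Its proof borrows the device of solving negative and positive frequencies in opposite time directions from \cite{KPV03}, and its combination with Strichartz norms and truncated weights from \cite{IK}. For the general scheme of passing from $L^2$ to $L^p$ Carleman estimates by localization, see \cite{KoT}.

Section 2 is devoted to this estimate. Theorems \ref{T1} and \ref{T2} are proved in section 3, and Theorems \ref{T3} and \ref{T4} in section 4.

\section{Preliminary Estimates}

In this section the time interval is $I=[-\tau_0,\tau_0]$, with $\tau_0\le1/2$. We write $x=(x_1,x')$ and
$$
D=-i\partial_{x_1},\qquad H=\Delta+|x|^2,\qquad H'=\Delta_{x'}+|x'|^2,
$$
with $H'=0$ if $n=1$. Let $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, let $(\cdot,\cdot)$ be the scalar product of $L^2(\R^n)$, and set
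$$
X=L^\infty_tL^2_x\cap L^{p_0}_tL^{q_0}_x,\qquad N=L^1_tL^2_x+L^{p_0'}_tL^{q_0'}_x,
$$
$$
\|f\|_Y=\|\langle D\rangle^{1/2}f\|_{L^2_{x,t}},\qquad \|f\|_{Y^*}=\|\langle D\rangle^{-1/2}f\|_{L^2_{x,t}},
$$
$$
B(f)=\|f(-\tau_0)\|_2+\|f(\tau_0)\|_2 .
$$
H\"older's inequality gives
$$
\|Vf\|_N\le\|V\|_Z\|f\|_X,\qquad \int|(G,f)|\,dt\le\|G\|_N\|f\|_X .
$$

By Mehler's formula, $e^{itH}$ preserves the Schwartz class $\mathcal S$ and has a kernel of modulus $(2\pi|\sinh2t|)^{-n/2}\le C|t|^{-n/2}$. Hence the Strichartz estimate
\begin{equation}\label{str}
\|w\|_X\lesssim\|w(-\tau_0)\|_2+\|(\partial_t-iH)w\|_N
\end{equation}
holds, see \cite{Ca}, \cite{KT}. Implicit constants never depend on $\tau_0$ or on the parameter $R$ introduced below.

Let $\psi_j(x_1)$ be functions which are uniformly bounded in $C^1$ and whose supports have bounded overlap. Interpolation between $L^2$ and $H^1$ gives
\begin{equation}\label{loc}
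\sum_j\|\psi_jf\|_Y^2\lesssim\|f\|_Y^2 .
\end{equation}

For real functions $\sigma(x_1)$ and $W(x_1)$ define
$$
\mathcal L=\partial_t-i(\partial_{x_1}^2+W+H')-2\sigma D\sigma .
$$
If $\Phi'=\sigma^2$ and $f=e^{\Phi(x_1)}w$, then expanding $(\partial_{x_1}-\sigma^2)^2$ we find
\begin{equation}\label{conj}
\mathcal Lf=e^\Phi(\partial_t-iH)w+i(x_1^2+\sigma^4-W)f .
\end{equation}

We begin with a positive commutator estimate.

\begin{lemma}\label{L1}
Let $\sigma$ be smooth and bounded together with all its derivatives. Let $W\in C^1$, with $W'$ Lipschitz. Assume that
$$
|\sigma'|+|\sigma''|+|W''|\le K,\qquad W'\geq\sigma^2/4 .
$$
Then, for $f\in C^1(I:\mathcal S)$,
$$
\|\sigma f\|_Y^2\le C(K,n,p)\big(B(f)^2+\tau_0\|f\|_X^2+\|\mathcal Lf\|_N\|f\|_X\big).
$$
\end{lemma}

\begin{proof}
Let $h(\xi)=e^{-\xi^2/2}$ and $a(\xi)=\int_0^\xi h^2$. Let $k$ be the convolution kernel of $h(D)^2$, which is a Gaussian. For a function $b$ of one variable, the operator $i[a(D),b]$ has kernel
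$$
k(x-y)\int_0^1b'(y+\vartheta(x-y))\,d\vartheta,\qquad x,y\in\R .
$$
It follows that the kernels of $i[a(D),W]$ and of $h(D)W'h(D)$ both differ from $k(x-y)W'(x)$ by $O(Ke^{-c(x-y)^2})$. The kernels of $D[\sigma,a(D)]$ and $[\sigma,h(D)]$ are also $O(Ke^{-c(x-y)^2})$. Such kernels define operators of norm $O(K)$ on $L^2$. Therefore
\begin{align*}
(i[a(D),W]f,f)&\geq\tfrac14\|\sigma h(D)f\|_2^2-C\|f\|_2^2\geq\tfrac18\|h(D)\sigma f\|_2^2-C\|f\|_2^2,\\
\Re(\sigma D\sigma f,a(D)f)&=(Da(D)\sigma f,\sigma f)+\Re(\sigma f,D[\sigma,a(D)]f)\\
&\geq(Da(D)\sigma f,\sigma f)-C\|\sigma f\|_2\|f\|_2 .
\end{align*}
Since $a(D)$ commutes with $\partial_{x_1}^2+H'$,
$$
\frac d{dt}(a(D)f,f)=(i[a(D),W]f,f)+4\Re(\sigma D\sigma f,a(D)f)+2\Re(\mathcal Lf,a(D)f).
$$
Now $h(\xi)^2/8+4\xi a(\xi)\geq2c\langle\xi\rangle$ for some $c>0$. Absorbing the term $\|\sigma f\|_2\|f\|_2$, we get
$$
c\|\langle D\rangle^{1/2}\sigma f\|_2^2\le\frac d{dt}(a(D)f,f)+C\|f\|_2^2+2|(\mathcal Lf,a(D)f)| .
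$$
We integrate over $I$ and use that $a(D)$ is bounded on $L^2$ and on $L^{q_0}$, by Mikhlin's theorem in the variable $x_1$.
\end{proof}

The next lemma deals with the operator obtained from $\mathcal L$ by freezing $\sigma$ and $W'$.

\begin{lemma}\label{L2}
Let $\lambda>0$, $E\geq0$, $\mu\in\R$, and $A=\partial_{x_1}^2+\mu+Ex_1+H'$. If $g\in C^1(I:\mathcal S)$ satisfies
$$
\partial_tg=iAg+2\lambda Dg+G_1+G_2,
$$
then, uniformly in $\lambda$, $E$ and $\mu$,
$$
\|g\|_X\lesssim B(g)+\|G_1\|_N+\lambda^{-1/2}\|G_2\|_{Y^*}+\lambda^{1/2}\|g\|_{L^2_{x,t}} .
$$
\end{lemma}

\begin{proof}
The map $g\mapsto\overline g(x,-t)$ preserves the form of the equation and exchanges the signs of the frequencies. So it is enough to estimate $\one_{\{D<0\}}g$.

Put $\alpha(\xi)=\lambda(2\xi+\sgn\xi)$. Then $\partial_tg=iAg+\alpha(D)g+G$, where
$$
G=G_1+G_2-\lambda\sgn(D)g,\qquad \lambda^{-1/2}\|\lambda\sgn(D)g\|_{Y^*}\le\lambda^{1/2}\|g\|_{L^2_{x,t}} .
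$$
For any function $v$, let $\widetilde v(\xi,x',t)$ be the Fourier transform in $x_1$ of $e^{-itA}v(t)$. Since $e^{-itA}De^{itA}=D+Et$, we have
$$
\partial_t\widetilde g=\alpha(\xi+Et)\widetilde g+\widetilde G .
$$
As $E\geq0$, the set $J_\xi=\{t\in I:\xi+Et<0\}$ is an initial subinterval of $I$. Solving the equation on it gives
$$
\one_{\{D<0\}}g(t)=\mathcal T(t+\tau_0)g(-\tau_0)+\mathcal KG(t),\qquad \mathcal KG(t)=\int_{-\tau_0}^t\mathcal T(t-t')G(t')\,dt',
$$
where
$$
\mathcal T(t)=\one_{\{D<0\}}\,e^{-\lambda t(1+2|D|+Et)}\,e^{itA},\qquad t\geq0 .
$$

The first two factors of $\mathcal T(t)$ are uniformly bounded on $L^{q_0}$. Indeed, one is the Riesz projection and the other is a Poisson operator times a number at most $1$. The kernel of $e^{itA}$ is $O(|t|^{-n/2})$, because $e^{it(\partial^2_{x_1}+Ex_1)}$ differs from the free group by a translation and a modulation. So $\mathcal T(t)$ maps $L^{q_0'}$ to $L^{q_0}$ with norm $O(t^{-2/p_0})$. By the Hardy-Littlewood-Sobolev inequality,
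\begin{equation}\label{hls}
\mathcal K,\ \mathcal K^*:\ L^{p_0'}_tL^{q_0'}_x\to L^{p_0}_tL^{q_0}_x\quad\text{are uniformly bounded.}
\end{equation}

Now let $G$ be any test function, and let $v=\mathcal KG$ or $v=\mathcal K^*G$. Then $\widetilde v$ vanishes for $t\notin J_\xi$. On $J_\xi$ it solves $\pm\partial_t\widetilde v=\alpha(\xi+Et)\widetilde v+\widetilde G$, with zero data at the left or the right end point respectively. On this interval $\alpha(\xi+Et)\le-\lambda\langle\xi+Et\rangle$. Multiplying by $\overline{\widetilde v}$ and integrating, we obtain
$$
\|v\|^2_{L^\infty_tL^2_x}+\lambda\|v\|_Y^2\lesssim\int_I|(G,v)|\,dt .
$$
Together with \eqref{hls}, this gives
\begin{equation}\label{en}
\|v\|_{L^\infty_tL^2_x}+\lambda^{1/2}\|v\|_Y\lesssim\min\big\{\|G\|_{L^1_tL^2_x},\ \lambda^{-1/2}\|G\|_{Y^*},\ \|G\|_{L^{p_0'}_tL^{q_0'}_x}\big\}.
\end{equation}
The last of these bounds for $\mathcal K^*$ yields, by duality,
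$$
\|\mathcal KG\|_{L^{p_0}_tL^{q_0}_x}\lesssim\min\big\{\|G\|_{L^1_tL^2_x},\ \lambda^{-1/2}\|G\|_{Y^*}\big\},\qquad
\|\mathcal T(t+\tau_0)g_0\|_{L^{p_0}_tL^{q_0}_x}\lesssim\|g_0\|_2 .
$$
These estimates, \eqref{hls} and \eqref{en} prove the lemma.
\end{proof}

We now construct the weight. Fix $\varphi\in C^\infty(\R)$ with
$$
\varphi(y)=1-\tfrac14(y-1)^2\qquad\text{for }y\geq-1/4,
$$
such that $1/2\le\varphi\le1$ for $y\le-1/4$ and $\varphi$ is constant for $y\le-1$. Then
\begin{equation}\label{force}
y+\varphi\varphi'=y+\tfrac12(1-y)\varphi\geq\tfrac18\qquad\text{on }[-\tfrac14,3].
\end{equation}
To see this, use $\varphi\geq3/5$ on $[-1/4,1]$ and $\varphi\le1$ on $[1,3]$. The fact that \eqref{force} holds for some \emph{negative} $y$ is what will take us beyond the convex hull.

Fix a smooth non-decreasing function $\varsigma$ with $\varsigma(v)=0$ for $v\le0$ and $\varsigma(v)=\sqrt v$ for $v\geq1$. For $R$ large set
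$$
\sigma(x_1)=\varsigma\big(R\varphi(x_1/R)\big),\qquad\rho=\sigma^2,\qquad\Phi(x_1)=\int_{-R/4}^{x_1}\rho .
$$
On $\{x_1\le3R\}$, the first two derivatives of $R\varphi(x_1/R)$ are $O(1)$ and $O(1/R)$. Hence
\begin{equation}\label{wt}
\begin{gathered}
|\sigma'|+|\sigma''|+|\rho'|+|(\rho^2)''|\le C,\qquad 0\le\rho\le R,\qquad\Phi\le4R^2,\\
\rho\geq R/2\ \text{ if }x_1\le2R,\qquad \rho=0\ \text{ if }x_1\geq3R,\\
\rho=R\varphi(x_1/R)\geq1\ \text{ if }x_1\le3R-2 .
\end{gathered}
\end{equation}
Let $W=x_1^2+\rho^2$ for $x_1\geq-R/4$, and extend $W$ to the left as an affine function, so that $W\in C^1$. By \eqref{force} and \eqref{wt}, for $R$ large,
\begin{equation}\label{W}
|W''|\le C,\qquad W'\geq R/4\geq\sigma^2/4\qquad\text{on }\R .
\end{equation}

Near the point where the weight becomes constant we need a local smoothing estimate which is uniform in $R$.

\begin{lemma}\label{L3}
If $G\in Y^*$ is supported in $\{3R-3\le x_1\le3R-2\}$, then
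$$
\Big\|\int_{-\tau_0}^te^{i(t-t')H}G(t')\,dt'\Big\|_X\lesssim\|G\|_{Y^*}.
$$
\end{lemma}

\begin{proof}
Let $\sigma_*$ be a fixed smooth function of $x_1-3R$ with values in $[0,1]$, equal to $1$ for $x_1\le3R$ and to $0$ for $x_1\geq3R+1$. Put $\Phi_*=-\int_{x_1}^\infty\sigma_*^2$ and $f=e^{\Phi_*}e^{itH}w_0$, with $w_0\in\mathcal S$. By \eqref{str}, $\|f\|_X\lesssim\|w_0\|_2$.

Let $\mathcal L_*$ be the operator $\mathcal L$ built from $\sigma_*$ and $W$. We have
$$
|W-x_1^2|\le C(3R-x_1)_+^2,\qquad \Phi_*\le-(3R-x_1)_+ ,
$$
so \eqref{conj} gives $\|\mathcal L_*f\|_N\lesssim\|w_0\|_2$. Lemma \ref{L1} now shows that $\|\sigma_*f\|_Y\lesssim\|w_0\|_2$. By \eqref{loc},
$$
\|\psi(x_1-3R)e^{itH}w_0\|_Y\lesssim\|w_0\|_2
$$
for a fixed $\psi\in C_0^\infty(-4,0)$ equal to $1$ near $[-3,-2]$.

By duality, $\|\int_Je^{-it'H}G\,dt'\|_2\lesssim\|G\|_{Y^*}$ for every interval $J\subset I$. This is the $L^\infty_tL^2_x$ bound. With \eqref{str}, it also gives the $L^{p_0}_tL^{q_0}_x$ bound for the integral over all of $I$. As $p_0>2$, the Christ-Kiselev lemma \cite{CK} allows us to restrict the integral to $t'<t$.
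\end{proof}

We can now prove the Carleman estimate.

\begin{lemma}\label{L4}
There are $\tau_0,R_0,C_0>0$, depending only on $n$ and $p$, with the following property. If $R\geq R_0$, $w\in C(I:L^2)$ and $G=(\partial_t-iH)w\in N$, then
\begin{equation}\label{carl}
\|e^\Phi w\|_X+\|\sigma e^\Phi w\|_{L^2_{x,t}}\le C_0\big(B(e^\Phi w)+\|e^\Phi G\|_N+\|w\|_{L^\infty_tL^2_x}\big).
\end{equation}
\end{lemma}

\begin{proof}
For fixed $R$, the functions $e^\Phi$ and $\sigma$ are bounded together with their derivatives. Approximating $w(-\tau_0)$ and $G$ by test functions and using \eqref{str}, we may assume $w\in C^1(I:\mathcal S)$. Let $f=e^\Phi w$, and let $\mathcal R$ be the sum in parentheses in \eqref{carl}.

The function $x_1^2+\rho^2-W$ vanishes for $x_1\geq-R/4$. For $x_1<-R/4$ it is $O(|x_1+R/4|^2)$, while $\Phi\le-|x_1+R/4|$ there. So \eqref{conj} gives $\|\mathcal Lf\|_N\lesssim\mathcal R$. By \eqref{wt}, \eqref{W} and Lemma \ref{L1},
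\begin{equation}\label{A}
\|\sigma f\|_Y^2\lesssim\mathcal R^2+\tau_0\|f\|_X^2+\mathcal R\|f\|_X .
\end{equation}
We claim that
\begin{equation}\label{B}
\|f\|_X\lesssim\mathcal R+\|\sigma f\|_Y .
\end{equation}
For $\tau_0$ small, \eqref{A} and \eqref{B} imply \eqref{carl}.

To prove \eqref{B}, take $0\le\chi\in C_0^\infty(-1,1)$ whose integer translates add up to $1$. For $j\geq1$ put $\nu_j=3R-2-j$ and $\chi_j=\chi(x_1-\nu_j)$, and let $\chi_0=1-\sum_{j\geq1}\chi_j$.

Consider first $j\geq1$. Let $\lambda_j=\rho(\nu_j)\geq1$ and $W_j=W(\nu_j)+W'(\nu_j)(x_1-\nu_j)$. On $\{|x_1-\nu_j|\le1\}$ we have
$$
\rho\geq1,\qquad \rho\simeq\lambda_j,\qquad |\rho-\lambda_j|+|W-W_j|\le C .
$$
Using $2\sigma D\sigma=2\rho D-i\rho'$, one finds that $g_j=\chi_jf$ satisfies
$$
\partial_tg_j=i(\partial_{x_1}^2+W_j+H')g_j+2\lambda_jDg_j+\chi_j\mathcal Lf+D(A_jf)+B_jf,
$$
with
$$
A_j=2\chi_j'+2(\rho-\lambda_j)\chi_j,\qquad B_j=i\big(\chi_j''+2\rho\chi_j'+(\rho'+W-W_j)\chi_j\big).
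$$
The functions $A_j/\sigma$ are uniformly bounded in $C^1$, and $|B_j|\lesssim\lambda_j$. Since $W'(\nu_j)\geq0$, Lemma \ref{L2} applies and gives
$$
\|g_j\|_X\lesssim B(g_j)+\|\chi_j\mathcal Lf\|_N+\|(A_j/\sigma)\sigma f\|_Y+\|\sigma f\|_{L^2_{x,t}(|x_1-\nu_j|<1)} .
$$
The exponents in $X$ are at least $2$, and those in $N$ are at most $2$. So Minkowski's inequality and the bounded overlap of the supports give
$$
\Big\|\sum_{j\geq1}g_j\Big\|_X^2\lesssim\sum_{j\geq1}\|g_j\|_X^2,\qquad\sum_{j\geq1}\|\chi_j\mathcal Lf\|_N^2\lesssim\|\mathcal Lf\|_N^2 .
$$
Using \eqref{loc}, we conclude that $\|(1-\chi_0)f\|_X\lesssim\mathcal R+\|\sigma f\|_Y$.

It remains to treat $\chi_0f$. The function $\chi_0$ is supported in $\{x_1\geq3R-3\}$, where $e^\Phi$ is comparable to the constant $\Gamma=e^{\Phi(3R)}$. We have
$$
(\partial_t-iH)(\Gamma\chi_0w)=\Gamma\chi_0G+\big[2D(\Gamma\chi_0'w)+i\Gamma\chi_0''w\big].
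$$
The bracket is supported in $\{3R-3\le x_1\le3R-2\}$. The functions $\Gamma e^{-\Phi}\chi_0'/\sigma$ and $\Gamma e^{-\Phi}\chi_0''/\sigma$ are uniformly bounded in $C^1$, so by \eqref{loc} the $Y^*$ norm of the bracket is $O(\|\sigma f\|_Y)$. Then \eqref{str} and Lemma \ref{L3} give $\|\chi_0f\|_X\lesssim\mathcal R+\|\sigma f\|_Y$. This proves \eqref{B}.
\end{proof}

From now on $\tau_0$ is fixed as in Lemma \ref{L4}. Our last lemma combines the Appell and Galilean transformations with the lens transformation (see \cite{Ca}). Set
$$
\eta_\pm(\tau)=\sinh2(\tau_0\pm\tau),\qquad\omega(\tau)=\Big(\frac{\eta_+\eta_-}{2\sinh4\tau_0}\Big)^{1/2}.
$$
Since $2\eta_+\eta_-=\cosh4\tau_0-\cosh4\tau$, we have $0<\omega\le\omega(0)$ in the interior of $I$. For $t_0\le t\le T$, with $t_0<T$, put
\begin{equation}\label{d}
d(t)=\Big(\frac{(t-t_0)(T-t)}{T-t_0}\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{L5}
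Let $t_0<t_*<T$, let $R>0$, and let $\ell$ be an affine function of $t$. There exist a smooth function $y>0$ on $I$, an increasing diffeomorphism $\tau\mapsto t$ of $I$ onto $[t_0,T]$, and a smooth real function $\Theta$, such that
\begin{equation}\label{dy}
t(0)=t_*,\qquad d(t(\tau))=y(\tau)\omega(\tau),
\end{equation}
and the following holds. Put
\begin{equation}\label{change}
x=y(\tau)\Big(z+\frac R4\,\frac{\cosh2\tau}{\cosh2\tau_0}\,e_1\Big)+\ell(t)e_1,
\end{equation}
$$
w(z,\tau)=y^{n/2}e^{-i\Theta}u(x,t),\qquad\widetilde V(z,\tau)=y^2V(x,t).
$$
Then \eqref{eq} on $[t_0,T]$ becomes $\partial_\tau w=i(Hw+\widetilde Vw)$ on $I$. The maps $u\mapsto w$ and $V\mapsto\widetilde V$ preserve the norms of $X$ and $Z$ respectively.
\end{lemma}

\begin{proof}
Choose $\alpha,\beta>0$ with
$$
\alpha t_0+\beta T=(\alpha+\beta)t_*,\qquad 2\alpha\beta(T-t_0)\sinh4\tau_0=1,
$$
and define
$$
y=\frac1{\alpha\eta_-+\beta\eta_+},\qquad t=y\,(\alpha t_0\eta_-+\beta T\eta_+).
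$$
Then $t-t_0=\beta(T-t_0)y\eta_+$ and $T-t=\alpha(T-t_0)y\eta_-$, which gives \eqref{dy}. These identities also show that $y\cosh2\tau$, being a multiple of $y(\eta_++\eta_-)$, is affine in $t$. So \eqref{change} reads $x=yz+b(t)e_1$, with $b$ affine.

From $\eta_-\eta_+'-\eta_-'\eta_+=2\sinh4\tau_0$ we get $dt/d\tau=y^2$. From $\partial_\tau^2(1/y)=4/y$ we then get $y^3\ddot y=-4$, where dots denote derivatives in $t$. Take
$$
\Theta=\frac{\dot y}{4y}|x-be_1|^2+\frac{\dot b\,x_1}2-\frac{\dot b^2t}4 .
$$
The chain rule gives
$$
(i\partial_t+\Delta_x)u=y^{-n/2-2}e^{i\Theta}\big(i\partial_\tau+\Delta_z-\tfrac14y^3\ddot y\,|z|^2\big)w ,
$$
which is the stated equation. The invariance of the norms follows from $dt=y^2d\tau$, $2/p_0+n/q_0=n/2$ and $2/p+n/q=2$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

Let $u\not\equiv0$ solve \eqref{eq}, with \eqref{hypV} and \eqref{hypu}. Steps 1 to 5 prove Theorem \ref{T2}, and Step 6 deduces Theorem \ref{T1}. We shall use that the $Z$ norm of $V$ over a time interval tends to zero with the length of the interval, uniformly in its position. This holds because $p<\infty$.
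\vskip.1in

\underline{Step 1}: Normalization.

By the Strichartz estimates on short intervals, a solution which vanishes at one time vanishes identically. So $\{u(t):0\le t\le T\}$ is a compact subset of $L^2$ which does not contain $0$. Hence there are $L,\mu>0$ with $m(-L,t)\geq\mu$ for all $t$. We translate in $x_1$, which does not affect \eqref{hypV}, so that
\begin{equation}\label{low}
m(0,t)\geq\mu,\qquad0\le t\le T .
\end{equation}
In the new coordinates \eqref{PQ} holds with $P+L$ and $Q+L$ in place of $P$ and $Q$.
\vskip.1in

\underline{Step 2}: Two properties of the potential.

Let $\epsilon=1/(4C_0)$. First, we can write
\begin{equation}\label{split}
V=V^\flat+V^\sharp,\qquad\|V^\flat\|_{L^\infty_{x,t}}=M<\infty,\qquad\|V^\sharp\|_Z\le\epsilon .
\end{equation}
Indeed, truncate each of the two components of $V$ at a large height and use dominated convergence.

Second, there is $\Lambda>0$ such that, for every $t_0\in[0,T)$ and $d$ as in \eqref{d},
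\begin{equation}\label{small}
\|V\one_{\{t_0<t<T,\ x_1\geq\Lambda d(t)\}}\|_Z\le\epsilon .
\end{equation}
To see this, choose $r_0>0$ with $\|V\one_{\{x_1>r_0\}}\|_Z\le\epsilon/2$. At the remaining points of the set in \eqref{small} we have $d(t)\le r_0/\Lambda$, so $t$ is within $2r_0^2/\Lambda^2$ of $t_0$ or of $T$. These two time intervals contribute at most $\epsilon/2$ if $\Lambda$ is large.
\vskip.1in

\underline{Step 3}: Propagation of smallness.

We claim that there are $c_0>0$ and $\kappa\in(0,1)$, depending only on $n$ and $p$, and $s_0=s_0(u,V,T)$, with the following property. Let $s\geq s_0$, $0\le t_0<t_*<T$ and $a,a'\geq0$. Let $\ell$ be the affine function with $\ell(t_0)=a$ and $\ell(T)=a'$. If
\begin{equation}\label{in}
m(a,t_0)\le e^{-s},\qquad m(a',T)\le e^{-s},
\end{equation}
then
\begin{equation}\label{out}
m\big(\ell(t_*)-c_0\sqrt s\,d(t_*),\,t_*\big)\le e^{-\kappa s}.
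\end{equation}
It is essential that $s_0$ be independent of $t_0$, $t_*$, $a$ and $a'$.

Take $R=\sqrt s/2$, let $w$ and $\widetilde V$ be given by Lemma \ref{L5}, and put $f=e^{\Phi(z_1)}w$. Define
$$
\zeta=z_1+\frac R4,\qquad\gamma(\tau)=\frac14\Big(1-\frac{\cosh2\tau}{\cosh2\tau_0}\Big),\qquad\delta=\frac{\gamma(0)}4\in\Big(0,\frac1{16}\Big).
$$
Then \eqref{change} gives
\begin{equation}\label{x1}
x_1=\ell(t)+y(\tau)\big(\zeta-R\gamma(\tau)\big).
\end{equation}
Since $\gamma(\pm\tau_0)=0$, both half-spaces in \eqref{in} become $\{\zeta>0\}$. There $\Phi\le4R^2=s$, while $\Phi\le0$ on $\{\zeta\le0\}$. Thus $B(f)\le2+2\|u\|_X$, and Lemma \ref{L4} gives
\begin{equation}\label{app}
\|f\|_X+\|\sigma f\|_{L^2_{z,\tau}}\le C_0\big(2+3\|u\|_X+\|\widetilde Vf\|_N\big).
\end{equation}
The left hand side is finite, because $e^\Phi$ and $\sigma$ are bounded.
\vskip.1in

\underline{Step 4}: The potential term, and the proof of \eqref{out}.

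We divide $\R^n\times I$ into the three sets
\begin{gather*}
\Omega_1=\{\zeta\le2\delta R\},\qquad\Omega_2=\{\zeta>2\delta R,\ \zeta-R\gamma\geq\delta R\},\\
\Omega_3=\{\zeta>2\delta R,\ \zeta-R\gamma<\delta R\}.
\end{gather*}
Let $\Phi_1\geq0$ be the value of $\Phi$ at $\zeta=2\delta R$. Since $\Phi$ is non-decreasing,
$$
\|\one_{\Omega_1}\widetilde Vf\|_N\le e^{\Phi_1}\|V\|_Z\|u\|_X .
$$

On $\Omega_2$, \eqref{x1}, \eqref{dy} and $\ell\geq0$ give $x_1\geq\delta R\,d(t)/\omega(0)$. If $R\geq\Lambda\omega(0)/\delta$, then \eqref{small} shows that
$$
\|\one_{\Omega_2}\widetilde Vf\|_N\le\epsilon\|f\|_X .
$$

On $\Omega_3$ we have $\gamma(\tau)>\delta$, so $\tau$ lies in a fixed compact subset of the interior of $I$. Hence $y^2=d^2/\omega^2\le CT$ there. Also $\zeta\le5\delta R$ on $\Omega_3$, so $\sigma^2\geq R/2$ by \eqref{wt}. Using \eqref{split}, and the $L^1_\tau L^2_z$ norm for the bounded part, we get
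$$
\|\one_{\Omega_3}\widetilde Vf\|_N\le\epsilon\|f\|_X+CMTR^{-1/2}\|\sigma f\|_{L^2_{z,\tau}} .
$$

For $R$ large, the contributions of $\Omega_2$ and $\Omega_3$ are absorbed by the left hand side of \eqref{app}. Therefore $\|f\|_X\le C_1e^{\Phi_1}$, where $C_1$ depends only on $C_0$, $\|u\|_X$ and $\|V\|_Z$. On $\{\zeta>3\delta R\}$, \eqref{wt} gives $\Phi\geq\Phi_1+\delta R^2/2$. Hence
$$
\|w(\cdot,0)\|_{L^2(\zeta>3\delta R)}\le C_1e^{-\delta s/8}\le e^{-\delta s/16}
$$
for $s$ large. By \eqref{x1}, at $\tau=0$ this set is $\{x_1>\ell(t_*)-\delta Ry(0)\}$, and $y(0)=d(t_*)/\omega(0)$. We have proved \eqref{out} with
$$
c_0=\frac\delta{2\omega(0)},\qquad\kappa=\frac\delta{16}.
$$
None of the conditions imposed on $s$ involved $t_0$, $t_*$, $a$ or $a'$.
\vskip.1in

\underline{Step 5}: Iteration, and the proof of Theorem \ref{T2}.

Choose $\bar s\geq\max(s_0,1)$ such that $e^{-\kappa\bar s}<\mu$, $Q(\bar s)\geq L$, and \eqref{PQ} holds for $s\geq\bar s$. Given $S\geq\bar s/\kappa$, let $S_k=\kappa^kS$, and let $K$ be the last index with $S_K\geq\bar s$. For $k\le K$ put $Q_k=Q(S_k)+L\le2Q(S_k)$.

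We construct times $0=t_0<t_1<\dots<t_{K+1}<T$ and numbers $a_k$ such that
\begin{equation}\label{ind}
m(a_k,t_k)\le e^{-S_k},\qquad 0\le k\le K+1 .
\end{equation}
Since $e^{-S_k}<\mu$ for these $k$, \eqref{low} and \eqref{ind} force $a_k>0$.

We start with $a_0=P(S)+L$. Given $t_k$ and $a_k$, with $k\le K$, define $t_{k+1}\in(t_k,T)$ by
$$
\frac{t_{k+1}}{T-t_{k+1}}-\frac{t_k}{T-t_k}=h_k,\qquad h_k=\frac{c_0^2TS_k}{4Q_k^2}.
$$
Apply Step 3 on $[t_k,T]$, with $s=S_k$, $a=a_k$, $a'=Q_k$ and $t_*=t_{k+1}$. It gives \eqref{ind} for $k+1$, with
$$
a_{k+1}=\ell(t_{k+1})-c_0\sqrt{S_k}\,d(t_{k+1}).
$$

Set $b_k=Ta_k/(T-t_k)>0$. Since
$$
h_k=\frac{T(t_{k+1}-t_k)}{(T-t_k)(T-t_{k+1})},
$$
we have
$$
\frac{T\,\ell(t_{k+1})}{T-t_{k+1}}=b_k+Q_kh_k,\qquad\frac{T\,d(t_{k+1})}{T-t_{k+1}}=\sqrt{Th_k}.
$$
Therefore
$$
b_{k+1}=b_k+Q_kh_k-c_0\sqrt{TS_kh_k}=b_k-\frac{c_0^2TS_k}{4Q_k}.
$$
We add these identities, and use $b_0=P(S)+L$ and $b_{K+1}>0$. Since $Q$ is non-decreasing and $S_K<\bar s/\kappa$, we get
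$$
P(S)+L\geq\frac{c_0^2T}8\sum_{k=0}^K\frac{S_k}{Q(S_k)}\geq\frac{c_0^2\kappa T}8\sum_{k=0}^K\int_{S_k}^{S_k/\kappa}\frac{ds}{Q(s)}\geq\frac{c_0^2\kappa T}8\int_{\bar s/\kappa}^S\frac{ds}{Q(s)} .
$$
Here $L$ and $\bar s$ do not depend on $S$. So, with $c_*=c_0^2\kappa/8$, the supremum in \eqref{crit} is finite. This proves Theorem \ref{T2}.
\vskip.1in

\underline{Step 6}: Proof of Theorem \ref{T1}.

We return to the original coordinates and normalize $\|u(T)\|_2=1$. Suppose that \eqref{logint} fails, and put
$$
\theta(r)=\min\{r,\,-\log m(r,T)\},\qquad r\geq1 .
$$
This function is continuous, non-decreasing and unbounded. Moreover $\int_1^\infty\theta(r)r^{-2}dr=\infty$. This is clear if $\theta(r)<r$ for all large $r$. Otherwise $\theta(r)=r$ for arbitrarily large $r$, and each corresponding interval $[r,2r]$ contributes at least $1/2$.

Let $Q(s)=\min\{r\geq1:\theta(r)\geq s\}$ and $P(s)=|a|+1$. Then \eqref{PQ} holds and $Q(s)\geq s$. By Fubini's theorem,
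$$
\int_1^\infty\frac{ds}{Q(s)}=\int_1^\infty\int_{Q(s)}^\infty\frac{dr}{r^2}\,ds=\int_1^\infty\frac{(\theta(r)-1)_+}{r^2}\,dr=\infty .
$$
Theorem \ref{T2} gives $u\equiv0$, which is a contradiction. \qed

\section{Proof of Theorems \ref{T3} and \ref{T4}}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $p=q=(n+2)/2$, so that $p_0=q_0=2(n+2)/n$. The difference $u=u_1-u_2$ solves \eqref{eq} with
$$
V=\frac{F(u_1)-F(u_2)}{u_1-u_2},
$$
where we set $V=0$ if $u_1=u_2$. Given $\epsilon>0$, choose $\eta>0$ such that $|F'(z)|\le\epsilon$ for $|z|\le\eta$. The set $\Omega=\{|u_1|+|u_2|>\eta\}$ has finite measure, and $|V|\le\epsilon$ outside it. Under either hypothesis, $V\one_\Omega\in L^{(n+2)/2}_{x,t}$. So $V\in Z$ and
$$
\limsup_{r\to+\infty}\|V\one_{\{x_1>r\}}\|_Z\le\epsilon T .
$$
As $\epsilon$ is arbitrary, \eqref{hypV} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
If such a solution exists, then $m(r,T)\le Ce^{-\theta(r)}$. So \eqref{ingham} follows from Theorem \ref{T3} with $u_2=0$.

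Conversely, assume \eqref{ingham}. The hypotheses on $\theta$ imply that it is subadditive and that $\theta(r)\le C(1+r)$. We work in weighted modulation spaces (see \cite{Gr}), with a weight that depends on time. Let $\phi_{y,\xi}(x)=e^{i\xi\cdot x-|x-y|^2/2}$ and, for $0\le t\le T$,
$$
\|f\|_{(t)}=\iint|(f,\phi_{y,\xi})|\,e^{\theta(|y|+2(T-t)|\xi|)}\,dy\,d\xi .
$$
We have the inversion formula $f=c_n\iint(f,\phi_{y,\xi})\phi_{y,\xi}\,dy\,d\xi$. Gaussian integration gives, for $0\le h\le T$,
\begin{align*}
|(e^{ih\Delta}\phi_{y,\xi},\phi_{y',\xi'})|&\le Ce^{-c(|y'-y-2h\xi|^2+|\xi'-\xi|^2)},\\
|(\phi_{y',\xi'}\phi_{y'',\xi''},\phi_{y,\xi})|&\le Ce^{-c(|y-y'|^2+|y-y''|^2+|\xi-\xi'-\xi''|^2)}.
\end{align*}
For $t'\le t$ we also have
$$
|y+2(t-t')\xi|+2(T-t)|\xi|\le|y|+2(T-t')|\xi| .
$$
These facts and the subadditivity of $\theta$ show that, uniformly in $0\le t'\le t\le T$,
\begin{gather*}
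\|e^{i(t-t')\Delta}f\|_{(t)}\le C\|f\|_{(t')},\qquad\|fg\|_{(t)}\le C\|f\|_{(t)}\|g\|_{(t)},\\
\|\overline f\|_{(t)}=\|f\|_{(t)},\qquad\|e^{\theta(|x|)}f\|_{L^2\cap L^\infty}\le C\|f\|_{(t)} .
\end{gather*}
Consider the Banach space of all $u\in C([0,T]:L^2)$ with $\sup_t\|u(t)\|_{(t)}<\infty$. Every term of $F$ has degree at least two. So, if $\|u_0\|_{(0)}$ is small, the map
$$
u\mapsto e^{it\Delta}u_0+i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt'
$$
is a contraction on a small ball of this space. Its fixed point is a bounded solution with $e^{\theta(|x|)}u(\cdot,t)\in L^2$ for all $t\in[0,T]$.

It remains to find a non-zero $u_0\in C_0^\infty$ with $\|u_0\|_{(0)}<\infty$, since we can then multiply it by a small constant. For $A>0$, the function $\theta_A(r)=A\theta(r)+A\log(1+r)$ satisfies the same hypotheses as $\theta$. Ingham's theorem, a tensor product and a mollification give $0\neq u_0\in C_0^\infty(\R^n)$ with $|\widehat u_0(\xi)|\le Ce^{-\theta_A(|\xi|)}$. Then
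$$
|(u_0,\phi_{y,\xi})|\le C\min\{e^{-|y|^2/4},e^{-\theta_A(|\xi|)}\}\le Ce^{-|y|^2/8-\theta_A(|\xi|)/2}.
$$
Since $\theta(|y|+2T|\xi|)\le\theta(|y|)+(2T+1)\theta(|\xi|)$, we get $\|u_0\|_{(0)}<\infty$ for $A$ large.
\end{proof}

We close by justifying Remark (c) after Theorem \ref{T2}. Let $Q\geq1$, with $Q(s)/s^\gamma$ non-decreasing for some $\gamma>1/2$. We construct a non-zero free solution which satisfies \eqref{PQ} with
\begin{equation}\label{ex}
P(S)=C_\gamma T\Big(1+\int_1^S\frac{ds}{Q(s)}\Big).
\end{equation}
By taking tensor products we may assume $n=1$. Let $r_j=2e^2T/Q(j)$. Then $\sum_{j>k}r_j^2\le kr_k^2/(2\gamma-1)$. Let $U_j$ be independent random variables, uniformly distributed on $[-1,1]$. Let $f$ be the density of $\sum_{j\geq1}r_jU_j$, and take $u_0=e^{-ix^2/4T}f$.

The function $\widehat f$ is a multiple of $\prod_j\sin(r_j\xi)/(r_j\xi)$. The first factor is in $L^2$, and the factors with $2\le j\le k$ are at most $e^{-2}$ in modulus when $2T|\xi|\geq Q(k)$. By \eqref{free},
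$$
m(Q(k),T)\le Ce^{-2k}.
$$
By Hoeffding's inequality there is $C'=C'(\gamma)$ such that $\sum_{j>k}r_jU_j>C'kr_k$ has probability at most $e^{-4k}$. Since $f\le1/(2r_1)$ and $kr_k\le\sum_{j\le k}r_j$, it follows that
$$
m\Big((1+C')\sum_{j\le k}r_j,\ 0\Big)\le Ce^{-2k}.
$$
Taking $k$ to be the integer part of $s$, we obtain \eqref{PQ} with $P$ as in \eqref{ex}.

\begin{thebibliography}{99}

\bibitem{Ba} T. Bang, \emph{The theory of metric spaces applied to infinitely differentiable functions}, Math. Scand. \textbf{1} (1953), 137--152.

\bibitem{BRS} M. Bhowmik, S. K. Ray and S. Sen, \emph{Around uncertainty principles of Ingham-type on $\R^n$, $\mathbb T^n$ and two step nilpotent Lie groups}, arXiv:1605.09616.

\bibitem{Ca} R. Carles, \emph{Nonlinear Schr\"odinger equations with repulsive harmonic potential and applications}, SIAM J. Math. Anal. \textbf{35} (2003), 823--843.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

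\bibitem{EKPV10} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{The sharp Hardy uncertainty principle for Schr\"odinger evolutions}, Duke Math. J. \textbf{155} (2010), 163--187.

\bibitem{EKPV11} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{Uncertainty principle of Morgan type and Schr\"odinger evolutions}, J. London Math. Soc. \textbf{83} (2011), 187--207.

\bibitem{EKPV12} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, \emph{Uniqueness properties of solutions to Schr\"odinger equations}, Bull. Amer. Math. Soc. \textbf{49} (2012), 415--442.

\bibitem{Gr} K. Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{Hi} I. I. Hirschman, Jr., \emph{On the behaviour of Fourier transforms at infinity and on quasi-analytic classes of functions}, Amer. J. Math. \textbf{72} (1950), 200--213.

\bibitem{In} A. E. Ingham, \emph{A note on Fourier transforms}, J. London Math. Soc. \textbf{9} (1934), 29--32.

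\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{$L^p$ Carleman inequalities and uniqueness of solutions of nonlinear Schr\"odinger equations}, Acta Math. \textbf{193} (2004), 193--239.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KPV03} C. E. Kenig, G. Ponce and L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{56} (2003), 1247--1262.

\bibitem{KPV14} C. E. Kenig, G. Ponce and L. Vega, \emph{A theorem of Paley-Wiener type for Schr\"odinger evolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 539--557.

\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.

\bibitem{NSV} F. Nazarov, M. Sodin and A. Volberg, \emph{Lower bounds for quasianalytic functions, I. How to control smooth functions?}, arXiv:math/0208233.

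\bibitem{PW} R. Paley and N. Wiener, \emph{Fourier Transforms in the Complex Domain}, Amer. Math. Soc. Colloq. Publ. \textbf{19}, 1934.

\bibitem{SWZZ} Y. Song, Y. Wang, J. Zheng and R. Zhou, \emph{A Paley-Wiener type uniqueness result for the electromagnetic Schr\"odinger equation}, arXiv:2603.26144.

\bibitem{Zh} B.-Y. Zhang, \emph{Unique continuation properties of the nonlinear Schr\"odinger equation}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{127} (1997), 191--205.

\end{thebibliography}
\end{document}
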